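\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Bach-flat decompositions of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed oriented smooth four-manifold can be cut along copies of $S^3/Q_8$ into pieces which carry stationary solutions of conformal Bach flow. One piece is a compact anti-self-dual orbifold of scalar curvature $-1$, and the others are copies of a single scalar-flat self-dual ALE space. We also prove that the complement of a suitable finite set carries a complete anti-self-dual metric with Taub--NUT ends, and that every open oriented four-manifold carries a complete anti-self-dual metric. No stabilization by connected sums is needed.
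\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

In dimension four the critical points of the Weyl energy $\int |W|^2d\mu$ are the metrics whose Bach tensor $B$ vanishes. They are the metrics sought by the flow of Bahuaud and Helliwell (\cite{BH11}), and by the conformal Bach flow (CBF in short) of Chen, Lu and Qing (\cite{CLQ23}),
\begin{equation}\label{eq cbf}
\partial_t g=4\left(B(g)+pg\right),\qquad S_{g(t)}=s_0,
\end{equation}
where $S$ is the scalar curvature. A Bach-flat metric of constant scalar curvature is a stationary solution with $p=0$. Behind the study of such flows lies an existence question: does every four-manifold have a Bach-flat structure to flow to? No obstruction is known (see the introductions of \cite{ACR26, MM26}). But the two main sources of examples, Einstein metrics and half conformally flat metrics, are both obstructed.

Noncollapsed sequences of Bach-flat metrics of constant scalar curvature and bounded $L^2$-curvature degenerate to orbifolds, with scalar-flat Bach-flat ALE spaces bubbling off at the singular points (\cite{An05, TV05}). So the question has a natural weak form, in which one allows a Bach-flat orbifold together with such ALE spaces. This is also the kind of structure one would expect from a flow with surgery.

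The general existence theorem in the subject is due to Taubes (\cite{Ta92}). For any closed oriented $M$, the manifold $M\#\,\ell\,\overline{\mathbb{CP}}{}^2$ is anti-self-dual, that is, has a metric with $W^+=0$, when $\ell$ is large. Kovalev and Singer (\cite{KS01}) extended this to manifolds with cylindrical ends, and other gluing theorems are in \cite{DF89, Fl91, LS94, GV16}. Taubes' theorem changes the signature, and gives no structure on $M$ itself.

\vskip .1cm
Our main result answers the weak form of the question for all closed oriented four-manifolds. Let $Q_8$ be the quaternion group. Let $Z$ be the quotient of LeBrun's scalar-flat K\"ahler metric on $\mathcal O(-4)$ (\cite{Le88}) by a free antiholomorphic involution, with the orientation reversed (see \S\ref{subsec split}). It is a complete, scalar-flat, self-dual ALE manifold asymptotic to $\mathbb R^4/Q_8$.

\begin{theorem}\label{thm main}
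Let $M$ be a closed connected oriented smooth four-manifold. Then there is a compact oriented Riemannian orbifold $(Y,g)$, with finitely many singular points, all modeled on $\mathbb R^4/Q_8$, such that

\noindent (i) $g$ is anti-self-dual and $S_g=-1$;

\noindent (ii) $M$ is diffeomorphic, as an oriented manifold, to the result of replacing a small cone about each singular point of $Y$ by a copy of $Z$;

\noindent (iii) $Y$ has the same rational cohomology ring as $M$.
\end{theorem}

Thus each piece is a stationary solution of (\ref{eq cbf}). There is no restriction on the fundamental group, the intersection form or the smooth structure of $M$. The analogous statement for Einstein orbifolds and Ricci-flat ALE spaces is false, since the Hitchin--Thorpe inequality survives such decompositions. Cuts along $S^3$ would not suffice to produce half conformally flat pieces (Remark \ref{rem sphere cuts}).

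If one does not want to cut $M$, it is enough to allow isolated singularities.

\begin{theorem}\label{thm punctured}
Let $M$ be a closed connected oriented smooth four-manifold. Then there is a finite set $F\subset M$ such that $M\setminus F$ carries a complete anti-self-dual metric $g$ with the following property. On each end there is a Taub--NUT metric $h$, with radial coordinate $R$, such that
\[
|\nabla^i(g-h)|=O(R^{-\frac12-i}),\qquad i=0,1,2.
\]
In particular $g$ is Bach-flat, its Weyl energy is finite, and the punctures have zero conformal capacity.
\end{theorem}

On open manifolds no singularities are needed.

\begin{theorem}\label{thm open}
Every connected noncompact oriented smooth four-manifold without boundary carries a complete anti-self-dual metric.
\end{theorem}

For the interior of a compact manifold, Theorem \ref{thm open} follows from Taubes' theorem. It also covers manifolds of infinite topological type and all exotic $\mathbb R^4$'s.

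These results come from one gluing theorem. We call $X$ a \emph{bubble} if it is either Taub--NUT space, or a compact connected anti-self-dual orbifold which is unobstructed and not conformally flat. Orbifold singularities are always isolated in this article.

\begin{theorem}\label{thm gluing}
Let $(M^4,g_0)$ be a connected oriented complete Riemannian manifold of bounded geometry, and let $X$ be a bubble. For every small $d>0$ there is a uniformly discrete set $F\subset M$ such that the connected sum of $M$ with one copy of $X$ at each point of $F$ carries a smooth anti-self-dual metric $g$. Outside the balls of radius $d^{3/2}$ about the points of $F$ we have $|g-g_0|\le Cd$.
\end{theorem}

The idea that many small bubbles can cancel $W^+$ on average is Taubes', and the case of closed $M$ and $X=\overline{\mathbb{CP}}{}^2$ is his theorem. Our proof adjusts the sizes of the bubbles to cancel all moments of order at most two in each cell of a fine net. This makes the linear problem local, so that $M$ may be noncompact. The other new point is topological: half of $S^4$ can serve as a bubble.

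We do not prove that $M$ has a smooth Bach-flat metric. The necks in Theorem \ref{thm main} join pieces of opposite chirality, and opening them meets an obstruction of the type studied in \cite{GV16, MM26}. That problem remains open, as does the nonorientable case.

\vskip .1cm
The article is organized as follows. In \S\ref{sec bubble} we find the leading asymptotic term of a bubble and solve the linearized equation on it. In \S\ref{sec gluing} we prove Theorem \ref{thm gluing}. In \S\ref{sec closed} we split $S^4$, control the sign of the scalar curvature, and prove Theorem \ref{thm main}. In \S\ref{sec complete} we prove Theorems \ref{thm punctured} and \ref{thm open}.

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Linear theory of anti-self-dual bubbles}\label{sec bubble}

In this section we establish the two properties of a bubble that will be used. Seen from far away it is a point source for $W^+$ (Lemma \ref{lem source}), and the linearized equation on it can always be solved (Proposition \ref{prop inverse}). We start with notation.

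\subsection{The anti-self-duality equation}
Let $E_g$ be the bundle of trace-free symmetric endomorphisms of $\Lambda^+_g$, so that $W^+(g)$ is a section of $E_g$. Its fiber $E$ for Euclidean $\mathbb R^4$ is the irreducible $SO(4)$-module of self-dual algebraic Weyl tensors. Given two metrics $g$ and $g'$, the positive square root of $g^{-1}g'$ induces an isometry $\iota$ between $E_{g'}$ and $E_g$. For a small symmetric $2$-tensor $k$ we write
\[
\iota W^+(g+k)=W^+(g)+D_gk+N_g(k),
\]
where $D_g$ is linear and $N_g$ vanishes to second order. If $g$ is anti-self-dual, then diffeomorphism and conformal invariance give
\begin{equation}\label{eq invariance}
D_g(\mathcal L_\xi g)=0,\qquad D_{\phi^2g}(\phi^2k)=\phi^{-2}D_gk .
\end{equation}
If $g$ is also Ricci-flat, then there are nonzero constants $c_1,c_2$ such that (\cite{It95})
\begin{equation}\label{eq biharmonic}
(D_g^*\psi)_{ij}=c_1\nabla^k\nabla^l\psi_{ikjl},\qquad D_gD_g^*=c_2\Delta^2,
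\end{equation}
where $\Delta=\nabla^i\nabla_i$. In particular $D_gD_g^*$ is elliptic for any $g$. A compact anti-self-dual orbifold is \emph{unobstructed} if $\ker D_g^*=0$. We write $D_0$ for the Euclidean operator.

We call a positive function $r$ a \emph{scale} for $g$ if, for some $c>0$, it varies by a bounded factor on each ball $B(x,cr(x))$, and these balls have uniformly bounded geometry after rescaling by $r(x)^{-2}$. Here a ball may first be lifted to an orbifold chart or a local covering. Let $|T|_m(x)$ be the $C^{m,1/2}$-norm of a tensor $T$ on this ball, with lengths of tensors measured by $g$ and each derivative weighted by $r(x)$. Since $W^+$ is a smooth function of the $2$-jet of the metric, we have $r^2|D_gk|_2\le C|k|_4$, and
\begin{align}
r^2|N_g(k)-N_g(k')|_2&\le C(|k|_4+|k'|_4)\,|k-k'|_4, \label{eq quadratic}\\
r^2|\iota D_{g'}k-D_gk|_2&\le C|g'-g|_4\,|k|_4. \label{eq compare}
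\end{align}
The first inequality holds when $|k|_4$ and $|k'|_4$ are small, and the second when $|g'-g|_4$ is small.

\subsection{A bubble as a point source}\label{subsec source}
Let $(X,h)$ be a bubble, and fix a smooth point $y$ with $W(y)\neq0$. After a conformal change near $y$, we have oriented conformal normal coordinates $u$ at $y$ (\cite{LP87}). In them
\[
h_{ij}=\delta_{ij}+V'_{ikjl}u^ku^l+O(|u|^3),
\]
where $V'$ is a nonzero multiple of $W(y)$, hence anti-self-dual. Let $\vartheta$ be a smooth positive function on $X^*=X\setminus\{y\}$ which equals $|u|$ near $y$ and $1$ outside a neighborhood of $y$. Put $\gamma=\vartheta^{-4}h$.

The inversion $u\mapsto u/|u|^2$ reverses orientation. Composing it with a reflection, we obtain \emph{oriented} coordinates $x$ on the new end of $X^*$, in which
\begin{equation}\label{eq AF}
\gamma=\delta+V(x)+O(|x|^{-3}),\qquad V(x)_{ij}=V_{ikjl}\frac{x^kx^l}{|x|^4},\qquad 0\neq V\in E .
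\end{equation}
The expansion may be differentiated. The tensor $V(x)$ is trace-free and divergence-free, and it has mean zero on every sphere about the origin.

\begin{lemma}\label{lem source}
There is a constant $c_3\neq0$ with the following property. Let $\chi$ be a compactly supported smooth radial function which equals $1$ near $0$. Then for every $E$-valued polynomial $P$ of degree at most $2$,
\[
\int_{\mathbb R^4\setminus\{0\}}\langle D_0(\chi V(x)),P\rangle\,dx=-c_3\langle V,P(0)\rangle .
\]
\end{lemma}

\begin{proof}
By (\ref{eq biharmonic}) we have $D_0^*(V\log|x|)=-2c_1V(x)$. Since $\log |x|$ is a nonzero multiple of the fundamental solution of $\Delta^2$, it follows that $D_0V(x)=c_3V\delta_0$ as distributions, with $c_3\ne0$. Now $D_0^*P$ is constant, so the distributional pairing
\[
\langle D_0(\chi V(x)),P\rangle=\langle\chi V(x),D_0^*P\rangle
\]
vanishes. Subtracting the point mass gives the formula.
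\end{proof}

\subsection{A right inverse on the bubble}
Recall that Taub--NUT space is $\mathbb R^4$ with the complete hyperk\"ahler metric
\[
U\,d\mathbf x^2+U^{-1}(d\tau+\alpha)^2,\qquad U=1+\frac1{2R},\quad R=|\mathbf x|,\quad \mathbf x\in\mathbb R^3,\quad d\alpha=*dU .
\]
It is oriented so that $\Lambda^+$ is flat. Its circle fibers have bounded length, and $1+R$ is a scale on it, with the fibers unwrapped in the local coverings.

Fix a scale $\rho\ge1$ for $(X^*,\gamma)$ which equals $|x|$ far out on the end (\ref{eq AF}), and equals $1+R$ far out on the Taub--NUT end if there is one. Let $C^m_\nu$ be the space with norm $\sup\rho^{-\nu}|T|_m$.

\begin{proposition}\label{prop inverse}
The operator $D_\gamma:C^4_{-1/2}\to C^2_{-5/2}$ has a bounded right inverse $Q_X$. If a bounded sequence $f_n$ converges locally uniformly to $f$, then $Q_Xf_n$ converges locally uniformly to $Q_Xf$.
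\end{proposition}

\begin{proof}
By (\ref{eq invariance}) we may work on $X$ with its original metric $h$. Near $y$ the data then satisfy $|f|_2\le C|u|^{-3/2}$, and we need a solution of $D_hk=f$ with $|k|_4\le C|u|^{1/2}$. In both estimates the scale is $|u|$.

\emph{Case 1: $X$ is compact.} Let $\psi=(D_hD_h^*)^{-1}f$. The second and third derivatives of the Green kernel are $O(\operatorname{dist}^{-2})$ and $O(\operatorname{dist}^{-3})$. Hence
\begin{align*}
|\nabla^2\psi(u)-\nabla^2\psi(0)|\le{}& C\int_{|v|<2|u|}\left(|u-v|^{-2}+|v|^{-2}\right)|v|^{-3/2}dv\\
&+C|u|\int_{|v|>2|u|}|v|^{-9/2}dv\ \le\ C|u|^{1/2}.
\end{align*}
So $\psi=P+\psi'$ near $y$, where $P$ is a quadratic polynomial and $\psi'=O(|u|^{5/2})$. Schauder estimates give $|\psi'|_6\le C|u|^{5/2}$. Let $\xi$ be a fixed cutoff function times the linear vector field, with symmetric matrix, for which $\mathcal L_\xi h=D_h^*P$ at $y$. Then $k=D_h^*\psi-\mathcal L_\xi h$ is the required solution.

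\emph{Case 2: $X$ is Taub--NUT.} First apply the argument of Case 1, using a cutoff of the Dirichlet Green operator of a small ball. This reduces us to data which vanish near $y$. In a parallel frame of $E_h$, the equation $D_hD_h^*\psi=f$ is the scalar equation $c_2\Delta^2\psi=f$. So it suffices to invert $\Delta$ from weight $-\frac52$ to weight $-\frac12$, and from weight $-\frac12$ to weight $\frac32$. By Schauder estimates on the local coverings, only the $C^0$-bounds need proof.

On circle-invariant functions $\Delta=U^{-1}\Delta_{\mathbb R^3}$. Therefore
\[
\Delta(1+R)^{-1/2}\le-\tfrac14(1+R)^{-5/2},
\]
and by the maximum principle the Green operator provides the first inverse.

For the second, let $w\in C^4_{-1/2}$ and let $\bar w$ be its average over the fibers. Two derivatives along the fibers gain a factor $R^{-2}$, so $w-\bar w=O((1+R)^{-5/2})$. Let $\kappa(R)$ vanish near $R=0$ and equal $1$ for $R\geq1$. The function
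\[
v(\mathbf x)=-\frac1{4\pi}\int_{\mathbb R^3}\left(\frac1{|\mathbf x-\mathbf x'|}-\frac1{|\mathbf x'|}-\frac{\mathbf x\cdot\mathbf x'}{|\mathbf x'|^3}\right)(\kappa U\bar w)(\mathbf x')\,d\mathbf x'
\]
is $O((1+R)^{3/2})$, and its pullback to $X$ solves $\Delta v=\kappa\bar w$. The remainder $w-\kappa\bar w$ is removed by the Green operator. Having found $\psi$, we subtract a Lie derivative from $D_h^*\psi$ as in Case 1.

All operators used above are integral operators, so the last assertion follows from dominated convergence and the uniform Schauder bounds.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Existence of anti-self-dual metrics on multiple connected sums}\label{sec gluing}

In this section we prove Theorem \ref{thm gluing}. We cover $M$ by cells of size $d$, and insert in each cell a fixed pattern of bubbles of size about $d^2$ (\S\ref{subsec approx}). We then solve the linearized equation up to finitely many moments per cell (\S\ref{subsec parametrix}). Next we solve the nonlinear equation up to these moments, and remove them by varying the sizes of the bubbles (\S\ref{subsec solve}). Smoothness is proved in \S\ref{subsec regularity}.

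\subsection{The approximate solution}\label{subsec approx}
Let $\mathcal P$ be the space of $E$-valued polynomials on $\mathbb R^4$ of degree at most $2$. For $\xi\in\mathbb R^4$ and $A\in SO(4)$, define $v(\xi,A)\in\mathcal P^*$ by
\[
v(\xi,A)(P)=-c_3\langle AV,P(\xi)\rangle .
\]

\begin{lemma}\label{lem span}
There are distinct points $\xi_1,\dots,\xi_J\in B(0,\frac14)$ and rotations $A_1,\dots,A_J$ such that every element of $\mathcal P^*$ is a nonnegative combination of the $v_i=v(\xi_i,A_i)$.
\end{lemma}

\begin{proof}
Suppose that $v(\xi,A)(P)\ge0$ for all $\xi\in B(0,\frac14)$ and all $A$. The average of $AV$ over $SO(4)$ is zero, so all these numbers vanish. Since $E$ is irreducible, $P=0$. Hence the convex cone generated by all the $v(\xi,A)$ is $\mathcal P^*$, and finitely many of them suffice. This property is open, so we may perturb the points to make them distinct.
\end{proof}

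It follows that there are a vector $t^*\in\mathbb R^J$ with all entries at least $1$, and a linear map $T:\mathcal P^*\to\mathbb R^J$, such that
\[
\sum_i t^*_iv_i=0,\qquad \sum_i(Tb)_iv_i=b\quad\text{for all }b\in \mathcal P^*.
\]
Fix $\epsilon_0>0$ and a ball $B_*$ such that the closures of $B_*$ and of the $B(\xi_i,2\epsilon_0)$ are disjoint and lie in $B(0,\frac12)$.

Let $\{z_a\}$ be a maximal $2d$-separated subset of $M$. Choose a partition of unity $\{\varphi_a\}$ such that $\varphi_a$ is supported in $B(z_a,3d)$, equals $1$ on $B(z_a,d/2)$, and satisfies $|\nabla^m\varphi_a|\le C_md^{-m}$. Take oriented normal coordinates $x$ on $B(z_a,r_0)$, where $r_0>0$ is small and independent of $d$. Let $\delta_a$ be the Euclidean metric in these coordinates.

For $j=(a,i)$ let $x_j$ be the point with coordinates $d\xi_i$. These points form the set $F$. Put
\[
\chi_j=\chi\left(\frac{|x-x_j|}{\epsilon_0d}\right),
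\]
where $\chi$ is a fixed cutoff which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let $g'$ be the metric obtained from $g_0$ by replacing it with $(1-\chi_j)g_0+\chi_j\delta_a$ near each $x_j$. The curvature of $g'$ is bounded independently of $d$, and so are the functionals $b_a\in\mathcal P^*$ given by
\[
b_a(P)=d^{-4}\int\left\langle\varphi_a\,\iota W^+(g'),P(x/d)\right\rangle dx .
\]

Our parameters are elements $s_a\in\mathcal P^*$ with $|s_a|\le1$. They determine the numbers
\begin{equation}\label{eq sizes}
(t_{a,1},\dots,t_{a,J})=\mu t^*+T(s_a-b_a),\qquad \lambda_j=\sqrt{t_j}\,d^2 .
\end{equation}
We have $t_j\ge\mu-C_1$, with $C_1$ independent of $\mu$ and $d$. We fix any $\mu\ge C_1+1$. From now on, constants may depend on $\mu$ but not on $d$ or $s$, and $o(1)$ refers to $d\to0$.

Attach a copy of $(X^*,\lambda_j^2\gamma)$ at $x_j$, by identifying the point $x'$ in the chart (\ref{eq AF}) with $x_j+\lambda_jA_ix'$. Call this metric $\gamma_j$. On the resulting connected sum $Y$ define
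\[
g_s=(1-\chi_j)g_0+\chi_j\gamma_j
\]
on the $j$-th bubble and its neck, and $g_s=g_0$ elsewhere.

Let $r=\lambda_j\rho$ on the $j$-th bubble, and let $r$ be comparable to $\min\{d,\operatorname{dist}(\cdot,F)\}$ on the rest of $Y$. We take $r=|x-x_j|$ on the necks. Then $r$ is a scale for $g_s$, uniformly in $d$ and $s$, and $r\ge cd^2$. We use the Banach spaces with norms
\[
\|k\|_{\mathcal X}=\sup_Y\,d^{-2}(r/d)^{1/2}|k|_4,\qquad \|f\|_{\mathcal Y}=\sup_Y\,(r/d)^{5/2}|f|_2 .
\]
Since $|k|_4\le Cd^{3/2}\|k\|_{\mathcal X}$, inequality (\ref{eq quadratic}) gives
\begin{equation}\label{eq N small}
\|N_{g_s}(k)-N_{g_s}(k')\|_{\mathcal Y}\le Cd^{3/2}\left(\|k\|_{\mathcal X}+\|k'\|_{\mathcal X}\right)\|k-k'\|_{\mathcal X}
\end{equation}
on any fixed ball of $\mathcal X$, when $d$ is small.

Let $\eta_j$ be a cutoff which equals $1$ on the $j$-th bubble and on its neck for $r\le d^{3/2}$, and vanishes beyond the sphere $r=2d^{3/2}$ of that neck. Put $\eta=\sum\eta_j$. For $f\in\mathcal Y$ let $f_a=\iota(\varphi_a(1-\eta)f)$, which we regard as an $E$-valued function on $\mathbb R^4$. Define its moments $m_a(f)\in\mathcal P^*$ by
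\[
m_a(f)(P)=d^{-4}\int\langle f_a,P(x/d)\rangle\,dx .
\]
Since $|x|^{-5/2}$ is locally integrable, $|m_a(f)|\le C\|f\|_{\mathcal Y}$.

\begin{lemma}\label{lem error}
The error $e_s=W^+(g_s)$ satisfies $\|e_s\|_{\mathcal Y}\le C$ and $m_a(e_s)=s_a+O(d)$.
\end{lemma}

\begin{proof}
The error vanishes where $\chi_j=1$, and equals $W^+(g')$ away from the supports of the $\chi_j$. On the annulus $\epsilon_0d\le|x-x_j|\le2\epsilon_0d$, the expansion (\ref{eq AF}) gives
\begin{equation}\label{eq annulus}
g_s=g'+t_jd^4\chi_j\,(A_iV)(x-x_j)+O(d^3)
\end{equation}
in the scaled norms. There both $g_s$ and $g'$ are within $O(d^2)$ of $\delta_a$. By (\ref{eq quadratic}),
\[
\iota e_s=\iota W^+(g')+t_jd^4D_0\big(\chi_j\,(A_iV)(x-x_j)\big)+O(d).
\]
This proves the first claim. By Lemma \ref{lem source} and (\ref{eq sizes}),
\[
m_a(e_s)=b_a+\sum_i t_{a,i}v_i+O(d)=s_a+O(d). \qedhere
\]
\end{proof}

\subsection{The linearized equation}\label{subsec parametrix}
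Fix a linear map $\omega:\mathcal P^*\to C_c^\infty(B_*,E)$ such that $\int\langle\omega(b),P\rangle dx=b(P)$. Define
\[
\omega_a(x)=\omega(m_a(f))(x/d),\qquad \Pi f=\sum_a\iota^{-1}\omega_a .
\]

\begin{proposition}\label{prop parametrix}
There is a linear operator $Q:\mathcal Y\to\mathcal X$ with $\|Q\|\le C$ such that
\[
D_{g_s}Qf=f-\Pi f+\mathcal Rf,\qquad \|\mathcal R\|\le C|\log d|^{-1}.
\]
\end{proposition}

\begin{proof}
Assume $\|f\|_{\mathcal Y}\le1$. We use two families of cutoff functions, which on the necks depend only on $\log r/\log d$. The function $\chi^{\rm in}_j$ equals $1$ on the $j$-th bubble and on its neck for $r\le d^{4/3}$, and vanishes beyond $r=d^{7/6}$. The function $\chi^{\rm out}$ vanishes on the bubbles and on the necks for $r\le d^{11/6}$, and equals $1$ beyond $r=d^{5/3}$. Their scaled derivatives of positive order are $O(|\log d|^{-1})$. Hence their commutators with $D_{g_s}$ have norm $O(|\log d|^{-1})$ from $\mathcal X$ to $\mathcal Y$.

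\emph{Step 1: the bubbles.} Apply Proposition \ref{prop inverse}, rescaled by $\lambda_j$, to $\eta_jf$. We obtain $k_j$ with
\[
D_{\gamma_j}k_j=\eta_jf,\qquad |k_j|_4\le Cd^2(d/r)^{1/2}.
\]
On the support of $\chi_j^{\rm in}$ we have $g_s=\gamma_j$, and $\chi_j^{\rm in}\eta_j=\eta_j$. The supports are disjoint. So $k^{\rm in}=\sum\chi_j^{\rm in}k_j$ is bounded in $\mathcal X$, and
\[
\|D_{g_s}k^{\rm in}-\eta f\|_{\mathcal Y}\le C|\log d|^{-1}.
\]

\emph{Step 2: the cells.} The function $w_a=f_a-\omega_a$ is supported in $B(0,3d)$, and its moments of order at most $2$ vanish. Let $\Gamma$ be the fundamental solution of $\Delta^2$ on $\mathbb R^4$, and put
\[
k_a=c_2^{-1}D_0^*(\Gamma*w_a).
\]
Then $D_0k_a=w_a$ by (\ref{eq biharmonic}), and $k_a$ is the convolution of $w_a$ with a kernel which is homogeneous of degree $-2$. We claim that on the support of $\chi^{\rm out}$ in $B(z_a,r_0)$,
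\begin{equation}\label{eq decay}
|k_a|_4\le Cd^2(d/r)^{1/2}(1+|x|/d)^{-5}.
\end{equation}
For $|x|\le6d$, the $C^0$-bound follows from
\[
\int_{\mathbb R^4}|x-v|^{-2}|v-x_j|^{-5/2}dv=C|x-x_j|^{-1/2}.
\]
For $|x|>6d$, subtract from the kernel its Taylor polynomial of degree $2$. As the moments vanish and $\int|w_a|\le Cd^4$, we get $|k_a|\le Cd^7|x|^{-5}$. Schauder estimates for $\Delta^2k_a=c_2^{-1}D_0^*w_a$ now give (\ref{eq decay}).

Let $\zeta_a$ be a fixed cutoff which equals $1$ on $B(z_a,r_0/2)$ and is supported in $B(z_a,r_0)$. Put
\[
k^{\rm out}=\chi^{\rm out}\sum_a\zeta_ak_a .
\]
Fix a point of $M$ and let $\ell_a$ be its distance from $z_a$. For $d\le\ell\le r_0$ there are at most $C(\ell/d)^4$ indices with $\ell_a\le\ell$. So, summing over the indices with $\ell_a\le r_0$,
\begin{equation}\label{eq sums}
\sum_a(1+\ell_a/d)^{-5}\le C,\qquad \sum_a\ell_a^2\,(1+\ell_a/d)^{-5}\le Cd .
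\end{equation}
The first inequality shows that $k^{\rm out}$ is bounded in $\mathcal X$.

On the support of $\chi^{\rm out}\zeta_a$ we have
\[
|g_s-\delta_a|_4\le C(\ell_a^2+d^2+d^4r^{-2})\le C(\ell_a^2+d^{1/3}).
\]
By (\ref{eq compare}), (\ref{eq decay}) and (\ref{eq sums}), replacing $D_{g_s}$ by $D_0$ in each term causes a total error $O(d^{1/3})$ in $\mathcal Y$. The derivatives of $\zeta_a$ are supported where $\ell_a\ge r_0/2$, so by (\ref{eq sums}) they contribute $O(d)$. Finally $\chi^{\rm out}\zeta_a=1$ on the support of $w_a$, and $\sum\iota^{-1}w_a=(1-\eta)f-\Pi f$. Therefore
\[
\|D_{g_s}k^{\rm out}-(1-\eta)f+\Pi f\|_{\mathcal Y}\le C|\log d|^{-1}.
\]
We take $Qf=k^{\rm in}+k^{\rm out}$.
\end{proof}

\subsection{The nonlinear equation}\label{subsec solve}

\begin{proposition}\label{prop solve}
For every small $d$ there are parameters $s$ and a tensor $k$ with $\|k\|_{\mathcal X}\le C$ such that $W^+(g_s+k)=0$.
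\end{proposition}

\begin{proof}
For fixed $s$, consider the equation
\begin{equation}\label{eq fixed point}
f=-e_s-\mathcal Rf-N_{g_s}(Qf).
\end{equation}
By Lemma \ref{lem error}, Proposition \ref{prop parametrix} and (\ref{eq N small}), the right side is a contraction of the ball $\|f+e_s\|_{\mathcal Y}\le1$ when $d$ is small. Its fixed point $f_s$ satisfies $\|f_s+e_s\|_{\mathcal Y}=o(1)$, and
\[
\iota W^+(g_s+Qf_s)=-\Pi f_s .
\]
Lemma \ref{lem error} gives $m_a(f_s)=-s_a+o(1)$, uniformly in $a$ and $s$. Hence
\[
\Phi(s)=\big(s_a+m_a(f_s)\big)_a
\]
maps the product of the unit balls $\{|s_a|\le1\}$ to itself.

We check that $\Phi$ is continuous in the product topology. Identify the connected sums for different $s$ by diffeomorphisms which are radial on the necks and depend smoothly on the $t_j$. The norms for different $s$ are then uniformly equivalent. Let $s^n\to s$. A subsequence of $f_{s^n}$ converges in $C^2_{\rm loc}$. Near any point, $Q$ involves only finitely many cells and bubbles. It is built from cutoffs, dilations, convolutions and $Q_X$, so it passes to the limit by Proposition \ref{prop inverse}. Thus the limit solves (\ref{eq fixed point}) for $s$ and lies in the same ball, and so it equals $f_s$. This proves continuity.

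By the Schauder--Tychonoff theorem, or by Brouwer's theorem when $M$ is closed, $\Phi$ has a fixed point $s$. For this $s$ all $m_a(f_s)$ vanish, so $\Pi f_s=0$. We take $k=Qf_s$.
\end{proof}

\subsection{Regularity and proof of Theorem \ref{thm gluing}}\label{subsec regularity}
The following lemma is standard (compare \cite{TV05, ACR26}).

\begin{lemma}\label{lem regularity}
An anti-self-dual metric $g$ of class $C^{4,1/2}$ on an orbifold can be approximated in the fine $C^3$-topology by smooth anti-self-dual metrics.
\end{lemma}

\begin{proof}
On a small ball solve $6\Delta\phi=S\phi$ with boundary value $1$. Then $\phi>0$, and $\phi^2g$ is scalar-flat and of class $C^{4,1/2}$. Pass to its harmonic coordinates, which are $C^{5,1/2}$. At a singular point both steps can be done equivariantly, by uniqueness in the Dirichlet problem.

A scalar-flat Bach-flat metric satisfies $\Delta\operatorname{Rc}=\operatorname{Rm}*\operatorname{Rc}$. Together with the elliptic equation for the metric in harmonic coordinates, this shows by bootstrapping that $\phi^2g$ is smooth in these coordinates. The transition maps between such charts are conformal maps between smooth scalar-flat metrics, hence smooth. So we obtain a smooth structure, $C^5$-compatible with the given one, in which $[g]$ has a smooth representative.

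Approximate the identity map between the two structures by a smooth diffeomorphism in the fine $C^4$-topology, averaging over the local group near singular points. Approximate the conformal factor by a smooth function. Pulling back gives the required metrics.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm gluing}]
Apply Lemma \ref{lem regularity} to the metric of Proposition \ref{prop solve}. Outside the balls of radius $d^{3/2}$ about $F$, we have $|g_s-g_0|\le C(d^2+d^4r^{-2})\le Cd$ and $|k|\le Cd^{7/4}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Decomposition of closed four-manifolds}\label{sec closed}

In this section we prove Theorem \ref{thm main}. We first make a bubble out of one half of $S^4$. We then show that the gluing can be arranged to give a conformal class of negative Yamabe type.

\subsection{A splitting of the four-sphere}\label{subsec split}
Let $\sigma_1,\sigma_2,\sigma_3$ be the standard left-invariant orthonormal coframe of the unit quaternions $S^3$, with $\sigma_3$ dual to the circles of right multiplication by $e^{i\theta}$. LeBrun's metric (\cite{Le88})
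\[
g_L=\frac{dq^2}{H}+q^2\left(\sigma_1^2+\sigma_2^2+H\sigma_3^2\right),\qquad H=(1-q^{-2})(1+3q^{-2}),
\]
on $(1,\infty)\times S^3/\langle i\rangle$ extends to a complete scalar-flat K\"ahler metric on $\mathcal O(-4)$. It is anti-self-dual for the complex orientation.

Right multiplication by the quaternion $j$ induces an isometric involution which preserves orientation. It acts as the antipodal map on the zero section, so it is free. Let $Z_0$ be the quotient, and let $Z$ be $Z_0$ with the opposite orientation. With $u=1/q$, the metric $u^4g_L$ extends smoothly over $u=0$ in the chart $\mathbb R^4/Q_8$. This gives a compact anti-self-dual orbifold
\[
X_0=Z_0\cup\{\infty\}.
\]

\begin{lemma}\label{lem X0}
(i) $X_0$ is a bubble of positive Yamabe type, and it is a rational homology sphere.

\noindent (ii) Replacing a cone about $\infty\in X_0$ by $Z$, by means of a suitable isometry of $S^3/Q_8$, gives $S^4$.
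\end{lemma}

\begin{proof}
(i) LeBrun and Maskit proved that the orbifold conformal compactification of a scalar-flat K\"ahler ALE surface is unobstructed (\cite[Theorem 4.2]{LM08}; see also \cite{Vi13}). This applies to the double cover $\mathcal O(-4)\cup\{\infty\}$ of $X_0$, and hence to $X_0$.

This double cover has trivial orbifold fundamental group. If it were conformally flat, it would have a developing map to $S^4$, which is impossible at a singular point.

The function $q^2$ is a positive Green function for the conformal Laplacian of $X_0$, with pole at $\infty$. Pairing it with the first eigenfunction shows that the Yamabe type is positive. Finally $Z_0$ retracts to $\mathbb{RP}^2$ and $S^3/Q_8$ is a rational homology sphere, so $X_0$ is one too.

(ii) We use the classical splitting of $S^4$ along the Veronese surfaces (see \cite{La82}). View $S^4$ as the unit sphere in the space of trace-free symmetric $3\times3$ matrices. The group $SU(2)$ acts on it through conjugation by $SO(3)$, with principal isotropy group $Q_8$. The half $\{\det\ge0\}$ is an equivariant disc bundle over $\mathbb{RP}^2=SU(2)/K$, where $K\supset Q_8$ is the normalizer of a maximal torus. Such a bundle is determined by the pair $(K,Q_8)$. Left multiplication exhibits $\{q\le2\}\subset Z_0$ as the bundle associated with the same pair.

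Orient $S^4$ so that $\{\det\ge0\}$ is this copy of $Z_0$. The antipodal map reverses orientation and exchanges the two halves, so $\{\det\le0\}$ is a copy of $Z$. The gluing map is equivariant. It is therefore a right translation, and hence an isometry of $S^3/Q_8$.
\end{proof}

\subsection{The sign of the scalar curvature}
Let $L=-6\Delta+S$ be the conformal Laplacian. For a smooth point $y\in X_0$, take conformal normal coordinates as in \S\ref{subsec source}, with conformal factor $1$ at $y$. By \cite[Lemma 6.4]{LP87}, the normalized Green function of $L$ has the expansion
\[
G=|u|^{-2}+A(y)+O(|u|),
\]
which may be differentiated twice.

\begin{lemma}\label{lem mass}
There is a smooth point $y\in X_0$ with $W(y)\neq0$ and $A(y)>0$.
\end{lemma}

\begin{proof}
Let $G_B$ be the Dirichlet Green function of a small invariant ball $B$ in the orbifold chart at $\infty$. By the maximum principle,
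\[
G\ge\sum_{\sigma\in Q_8}G_B(\sigma y,\cdot)\quad\text{on }B.
\]
As $y\to\infty$, the constant term in the expansion of $G_B(y,\cdot)$ stays bounded, while each of the other seven terms, evaluated at $y$, tends to $+\infty$. So $A(y)>0$ near $\infty$. Since $g_L$ is real analytic and not conformally flat, $W\neq0$ on a dense set.
\end{proof}

\begin{proposition}\label{prop negative}
Let $M$ be closed, let $X=X_0$, and take $y$ as in Lemma \ref{lem mass}. If $\mu$ in (\ref{eq sizes}) is large and then $d$ is small, the metric $g_s+k$ of Proposition \ref{prop solve} is of negative Yamabe type.
\end{proposition}

\begin{proof}
On $X^*$ the function $\phi=\vartheta^2G$ satisfies
\[
L_\gamma\phi=0,\qquad \phi=1+A|x|^{-2}+O(|x|^{-3}),\qquad A=A(y).
\]
Let $\phi_j$ be its copy on the $j$-th bubble. We use $v=1+\sum_j\chi_j(\phi_j-1)$ as a test function in
\[
\mathcal E_g(v)=\int_Y\left(6|\nabla v|^2+S_gv^2\right)d\mu_g=\int_YvL_gv\,d\mu_g .
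\]

First take $g=g_s$. Where $\chi_j=1$ we have $L_{g_s}v=0$. On the annulus in (\ref{eq annulus}) we have $v=1+O(d^2)$, and
\[
L_{g_s}v=S_{g_s}-6\Delta_{\delta_a}\left(\chi_jA\lambda_j^2|x-x_j|^{-2}\right)+O(d).
\]
The integral of the second term over the annulus is $-24\pi^2A\lambda_j^2$. The linearized scalar curvature of the middle term of (\ref{eq annulus}) has integral zero, because $V(x)$ is trace-free and divergence-free. Hence
\[
\mathcal E_{g_s}(v)=\int_MS_{g'}\,d\mu_{g'}-24\pi^2A\sum_jt_jd^4+O(d).
\]
The first term is bounded independently of $\mu$ and $d$. There are at least $cd^{-4}$ bubbles, and $t_j\ge\mu-C_1$. So we can fix $\mu$ such that $\mathcal E_{g_s}(v)\le-1$ for all small $d$.

Next we add $k$. The function $v$ is bounded, and
\[
|\operatorname{Rm}_{g_s}|+|\nabla v|^2+|\nabla^2v|\le C(1+d^4r^{-4}).
\]
Integrating by parts in the first variation of $\mathcal E$, we get
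\[
|\mathcal E_{g_s+k}(v)-\mathcal E_{g_s}(v)|\le C\int_Y|k|\,(1+d^4r^{-4})\,d\mu+C\int_Yr^{-2}|k|_4^2\,d\mu .
\]
Recall that $|k|_4\le Cd^2(d/r)^{1/2}$ and $r\ge cd^2$. So each cell, together with its bubbles, contributes $O(d^{11/2})$ to the right side. There are $O(d^{-4})$ cells, and hence $\mathcal E_{g_s+k}(v)<0$ for small $d$.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}
Choose any metric $g_0$ on $M$. By Propositions \ref{prop solve} and \ref{prop negative} and Lemma \ref{lem regularity}, some connected sum
\[
Y=M\#X_0\#\cdots\#X_0
\]
carries a smooth anti-self-dual metric of negative Yamabe type. The method of sub- and supersolutions applies on compact orbifolds, and gives a conformal metric with $S=-1$. This proves (i).

The connected sums are made at smooth points of $X_0$. By Lemma \ref{lem X0}(ii), replacing the cones by copies of $Z$ turns $Y$ into $M\#S^4\#\cdots\#S^4=M$. This proves (ii). Statement (iii) follows from Lemma \ref{lem X0}(i). \hfill$\square$

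\begin{remark}\label{rem sphere cuts}
The group $Q_8$ cannot be replaced by the trivial group. Suppose that $S^2\times S^2$ were a connected sum of half conformally flat manifolds. One summand would be simply connected, with $b_2=2$ and signature zero. By the signature formula it would be conformally flat, and by Kuiper's theorem (\cite{Ku49}) it would be $S^4$, a contradiction.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Complete anti-self-dual metrics}\label{sec complete}

We end with the other two applications of the gluing construction.

\subsection{Proof of Theorem \ref{thm punctured}}
Take $X$ to be Taub--NUT space. It is diffeomorphic to $\mathbb R^4$, so the connected sum $Y$ is diffeomorphic to $M\setminus F$. Far out on the $j$-th end, $g_s$ is a rescaled Taub--NUT metric, and the bound on $\|k\|_{\mathcal X}$ gives $|k|_4=O(R^{-1/2})$. By Lemma \ref{lem regularity} we obtain a smooth anti-self-dual metric with the stated decay. It is complete.

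On each end the volume growth is cubic and $|W|=O(R^{-5/2})$, so the Weyl energy is finite. A cutoff function which changes between $R$ and $2R$ has $\int|\nabla\chi|^4d\mu=O(R^{-1})$, so the punctures have zero conformal capacity. \hfill$\square$

\subsection{Proof of Theorem \ref{thm open}}
Every manifold $M$ has a complete metric $g_0$ of bounded geometry, that is, with positive injectivity radius and with all derivatives of the curvature bounded (\cite{MN15}). Apply Theorem \ref{thm gluing} with $X=X_0$. By construction, all connected sums are made inside the closed balls $\overline B(z_a,d/2)$. These balls are disjoint and form a locally finite family, and their complement in $M$ has an anti-self-dual metric.

Join each ball to infinity by a properly embedded ray. To keep the rays locally finite, fix a compact exhaustion $\{K_n\}$, and require that a ray starting in an unbounded component of $M\setminus K_n$ stays in that component. We may take the rays to avoid each other and the other balls. Each ball together with its ray has a closed collared neighborhood diffeomorphic to a half-space, and these neighborhoods can be taken disjoint and locally finite. Deleting them does not change the diffeomorphism type of $M$. Hence $M$ has an anti-self-dual metric, and a conformal change makes it complete. \hfill$\square$

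%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{CLQ23}

\bibitem[ACR26]{ACR26} R. Avalos, A. Cogo and A. Royo Abrego, \emph{Bach-flat metrics and global regularity of conformal structures}, arXiv:2610.35257.

\bibitem[An05]{An05} M. Anderson, \emph{Orbifold compactness for spaces of Riemannian metrics and applications}, Math. Ann. \textbf{331} (2005), 739--778.

\bibitem[BH11]{BH11} E. Bahuaud and D. Helliwell, \emph{Short-time existence for some higher-order geometric flows}, Comm. Partial Differential Equations \textbf{36} (2011), 2189--2207.

\bibitem[CLQ23]{CLQ23} J. Chen, P. Lu and J. Qing, \emph{Conformal Bach flow}, Ann. Global Anal. Geom. \textbf{63} (2023).

\bibitem[DF89]{DF89} S. Donaldson and R. Friedman, \emph{Connected sums of self-dual manifolds and deformations of singular spaces}, Nonlinearity \textbf{2} (1989), 197--239.

\bibitem[Fl91]{Fl91} A. Floer, \emph{Self-dual conformal structures on $l\mathbb{CP}^2$}, J. Differential Geom. \textbf{33} (1991), 551--573.

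\bibitem[GV16]{GV16} M. Gursky and J. Viaclovsky, \emph{Critical metrics on connected sums of Einstein four-manifolds}, Adv. Math. \textbf{292} (2016), 210--315.

\bibitem[It95]{It95} M. Itoh, \emph{The Weitzenb\"ock formula for the Bach operator}, Nagoya Math. J. \textbf{137} (1995), 149--181.

\bibitem[KS01]{KS01} A. Kovalev and M. Singer, \emph{Gluing theorems for complete anti-self-dual spaces}, Geom. Funct. Anal. \textbf{11} (2001), 1229--1281.

\bibitem[Ku49]{Ku49} N. Kuiper, \emph{On conformally-flat spaces in the large}, Ann. of Math. \textbf{50} (1949), 916--924.

\bibitem[La82]{La82} T. Lawson, \emph{Splitting $S^4$ on $\mathbb{RP}^2$ via the branched cover of $\mathbb{CP}^2$ over $S^4$}, Proc. Amer. Math. Soc. \textbf{86} (1982), 328--330.

\bibitem[Le88]{Le88} C. LeBrun, \emph{Counter-examples to the generalized positive action conjecture}, Comm. Math. Phys. \textbf{118} (1988), 591--596.

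\bibitem[LM08]{LM08} C. LeBrun and B. Maskit, \emph{On optimal 4-dimensional metrics}, J. Geom. Anal. \textbf{18} (2008), 537--564.

\bibitem[LP87]{LP87} J. Lee and T. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. \textbf{17} (1987), 37--91.

\bibitem[LS94]{LS94} C. LeBrun and M. Singer, \emph{A Kummer-type construction of self-dual 4-manifolds}, Math. Ann. \textbf{300} (1994), 165--180.

\bibitem[MM26]{MM26} A. Malchiodi and F. Malizia, \emph{Decreasing Weyl's energy by connected sums with locally conformally flat manifolds}, arXiv:2604.17547.

\bibitem[MN15]{MN15} O. M\"uller and M. Nardmann, \emph{Every conformal class contains a metric of bounded geometry}, Math. Ann. \textbf{363} (2015), 143--174.

\bibitem[Ta92]{Ta92} C. Taubes, \emph{The existence of anti-self-dual conformal structures}, J. Differential Geom. \textbf{36} (1992), 163--253.

\bibitem[TV05]{TV05} G. Tian and J. Viaclovsky, \emph{Moduli spaces of critical Riemannian metrics in dimension four}, Adv. Math. \textbf{196} (2005), 346--372.

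\bibitem[Vi13]{Vi13} J. Viaclovsky, \emph{An index theorem on anti-self-dual orbifolds}, Int. Math. Res. Not. (2013); arXiv:1202.0578.

\end{thebibliography}

\end{document}
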